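\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Minimum-Cost Flow with Real Costs and\\ Real Capacities in $O(n^{5/2+\eps})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a randomized strongly polynomial algorithm for minimum-cost flow with arbitrary real costs, capacities, and demands. For every fixed $\eps>0$, it runs in $O(m^{1+\eps}+n^{3/2}m^{1/2+\eps})$ time with high probability on a graph with $n$ vertices and $m$ edges. On dense graphs, this lowers the exponent of Orlin's 1988 algorithm from $4$ to essentially $5/2$. Whenever $m\geq n^{1+\Omega(1)}$, the running time is polynomially smaller than $mn$.
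\end{abstract}

\section{Introduction}

This paper studies minimum-cost flow when all of the data are real numbers. An instance consists of a directed multigraph $G=(V,E)$, a cost $c_e\in\mathbb{R}$ and a capacity $u_e\in(0,\infty]$ for each edge, and a demand $b_v\in\mathbb{R}$ for each vertex. The goal is to find a cheapest flow $0\le x\le u$ whose net inflow at each vertex $v$ is $b_v$, or to report that the instance is infeasible or unbounded. Shortest paths with negative weights, maximum flow, assignment, and optimal transport are special cases.

Tardos~\cite{Tar85} gave the first strongly polynomial algorithm, and Galil and Tardos~\cite{GT88} obtained $\Ot(mn^2)$ time. Orlin's algorithm~\cite{Orl93}, announced in 1988, takes $O(m\log n\,(m+n\log n))$ time. To our knowledge, this is still the best published strongly polynomial bound. It is $\Ot(n^4)$ on dense graphs. If every capacity is infinite, Orlin's bound improves to $\Ot(mn)$. Maximum flow can be solved in $O(mn)$ time~\cite{KRT94,Orl13}; see also~\cite{DOSV25}.

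For polynomially bounded \emph{integer} data, minimum-cost flow takes $m^{1+o(1)}$ time~\cite{CKL22}. Fineman~\cite{Fin24} showed that $mn$ is not a barrier for \emph{real} data either in the special case of shortest paths, which he solved in $\Ot(mn^{8/9})$ time. Later work~\cite{HJQ25,LLZ26,KS26} improved that bound, and Hair, Li, Li, and Zhang~\cite{HLLZ26} reached $m^{1+o(1)}$.

The following theorem goes below $mn$ for the general problem on graphs that are not too sparse. The model is a Real RAM in which the input numbers are only added, subtracted, halved, and compared.\footnote{Every real number computed is therefore a dyadic combination of input numbers with coefficients of polynomial length. So the algorithm is also strongly polynomial in the usual sense for rational inputs.}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, a Las Vegas algorithm solves minimum-cost flow with real costs, capacities, and demands in $O(m^{1+\eps}+n^{3/2}m^{1/2+\eps})$ time with high probability, where $n=|V|$ and $m=|E|$.
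\end{theorem}

For $m=O(n)$ the theorem does not improve on Orlin's bound, and this paper does not settle whether almost-linear time is possible.

\subsection{Preliminaries}

The letters $n$ and $m$ always refer to the original input. An auxiliary instance has $\nu$ vertices and $s$ edges, both $O(m)$. Fix a small constant $\eps>0$ and let
\[ t=m^{\eps},\qquad \tau=m^{\eps^2},\qquad D=m/n . \]
The notation $\Ot$ hides powers of $\log m$, whose exponents may depend on $\eps$. The notation $\Oh$ hides a factor $m^{C\eps}$ for an absolute constant $C$. An edge is \defn{capacitated} if $u_e<\infty$.

\paragraph{Simplifying assumptions.} We assume that $m\ge n$ and that $m$ is large. We also assume that the input is feasible and bounded. This can be tested by one least-error flow computation and one shortest-path computation (Section~\ref{sec:prelim}).

\subsubsection*{Price functions and approximate solutions}

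A \defn{flow} is any vector $0\le x\le u$. Its \defn{error} is the $\ell_1$ distance between $b$ and its vector of net inflows. An edge $e=(v,w)$ gives two \defn{arcs}: the arc $(v,w)$, with cost $c_e$ and residual capacity $u_e-x_e$, and the arc $(w,v)$, with cost $-c_e$ and residual capacity $x_e$. An arc is \defn{residual} if its residual capacity is positive. A \defn{price function} $\pi:V\to\mathbb{R}$ gives each arc the reduced cost $c_\pi(v,w)=c(v,w)+\pi(v)-\pi(w)$.

A \defn{$(U,\gamma)$-solution} is a pair $(x,\pi)$ in which $x$ has error at most $U$ and every residual arc has reduced cost at least $-\gamma$. A $(0,0)$-solution is optimal. Capacity scaling~\cite{Orl93} lowers the first of these two \defn{tolerances}, and cost scaling~\cite{GT90} lowers the second. The algorithm here interleaves the two.

\subsection{Main Result}

The algorithm is recursive. Its progress is measured against a solution that it does not know.

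\begin{definition}
A \defn{task} is an instance together with targets $U_0,\gamma_0\ge0$ for which a $(U_0/8,\gamma_0/8)$-solution $(x^*,\pi^*)$, the \defn{reference}, is promised to exist. To solve the task is to find a $(U_0,\gamma_0)$-solution.

The \defn{slack} of an edge $e$ is $|c_{\pi^*}(e)|$, and its \defn{room} is $\min(x^*_e,u_e-x^*_e)$. An edge is \defn{loose} if its slack exceeds $\gamma_0$, and \defn{interior} if its room exceeds $U_0$. The task is \defn{$K$-bounded} if it has at most $K$ loose edges, at most $K$ capacitated edges, and at most $K/D$ interior edges.
\end{definition}

\begin{theorem}\label{thm:step}
Consider a $K$-bounded task with $\nu$ vertices and $s$ edges, of which $k$ are capacitated. With high probability, it can be solved in $\Oh(s)$ time plus a constant times the time spent on a sequence of $(K/t)$-bounded subtasks with the following properties.
\begin{enumerate}
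\item The subtasks have $\Ot(t\tau^2\nu)$ vertices in total, none of them isolated.
\item A subtask with $\nu'$ vertices has $\Ot(\nu'\sqrt K)$ uncapacitated edges, and has none if $K<Dt$.
\item The subtasks have at most $k+\Oh(\nu\sqrt K)$ capacitated edges in total, and at most $k$ if $K<Dt$.
\end{enumerate}
\end{theorem}

\paragraph{Theorem~\ref{thm:main} follows from Theorem~\ref{thm:step}.}
Take $U_0=\gamma_0=0$, and let the reference be a basic optimal solution. Its interior edges form a forest, so the input is $m$-bounded. Tasks at depth $\ell$ of the recursion have $K=m/t^\ell$. Once $K<1$ they have no edges, so the depth is at most $1/\eps+1$. Hence $\tau^{2\ell}=m^{O(\eps)}$, and the tasks at depth $\ell$ have $\Oh(nt^\ell)$ vertices in total.

The terms of the form $\nu\sqrt K$ arise only while $K\ge Dt$, which implies $t^\ell\le n$. At each such depth they sum to
\[ \Oh\bigl(nt^\ell\sqrt{m/t^\ell}\,\bigr)=\Oh(n^{3/2}m^{1/2}). \]
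So all tasks together have $\Oh(m+n^{3/2}m^{1/2})$ edges. Rescaling $\eps$ gives the stated time. The answer is checked for optimality, and the algorithm restarts if it exceeds its time bound.\qed

\paragraph{Sketch of algorithm.}
The pairs $(U,\gamma)$ form a quadrant, which the algorithm must cross to reach $(U_0,\gamma_0)$. Halving either tolerance takes $\Oh(s)$ time, but each axis may contain $\Theta(s)$ relevant scales. The algorithm cuts the quadrant into roughly $t\times t$ blocks. Within one block, much of the graph can be contracted or deleted. The number of vertices that remain is governed by $\nu$ monotone staircases, each of which meets only about $t$ blocks. The blocks therefore have about $t\nu$ vertices in total, rather than $t^2\nu$.

Each block receives a $1/t$ fraction of the loose edges. With few loose edges, a dense part of the graph moves almost rigidly when prices change, and most of its edges can be rerouted through a single new vertex. The growth of the recursion stops when blocks contain no interior edge, because their uncapacitated edges can then be discarded. The right block boundaries depend on the unknown reference, so the algorithm must also search for them.

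\subsubsection*{Outline}
Section~\ref{sec:prelim} collects basic facts about approximate solutions. Section~\ref{sec:overview} states the components and derives Theorem~\ref{th:dummy}\llap{\phantom{}}\ignorespaces\unskip\label{th:dummy}\ from them. Sections~\ref{sec:blocks}--\ref{sec:oneside} prove the components.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Polynomial factors.}
Let $N$ be a power of two with $N=\Theta(m^3)$. Write $p\lesssim q$ if $p\le m^Cq$ for an absolute constant $C$ known to the algorithm. Let $M=m^{O(1)}$ be a power of two exceeding $N^3$ times every factor hidden by $\lesssim$. None of those factors depends on $M$. A subroutine called on fewer than $m^\eps$ edges is padded to that size, so that ``polynomially bounded'' and ``with high probability'' can always refer to $m$.

\paragraph{Two subroutines.}
We use the following theorem whenever we need prices that make a given set of arcs nonnegative.

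\begin{theorem}[\cite{HLLZ26}]\label{thm:sssp}
A Las Vegas algorithm solves single-source shortest paths with real weights on $s$ edges in $s^{1+o(1)}$ time with high probability.
\end{theorem}

We also compute \defn{least-error flows} in $\Oh(s)$ time. To do so, give every edge cost $0$, join each vertex to a new root in both directions at cost $1$, and apply Theorem~\ref{thm:oneside} below.

\paragraph{Proximity.}
If two flows have error at most $U$, their difference decomposes conformally into at most $s$ cycles and into paths of total value at most $U$. The next three lemmas are two-tolerance versions of the fixing and contraction arguments of~\cite{Tar85,Orl93}.

\begin{lemma}\label{lem:prox}
Let $(x,\pi)$ and $(x',\pi')$ be $(U,\gamma)$-solutions. Every arc whose residual capacity under $x'$ exceeds $U$ has $c_\pi\ge-2\nu\gamma$.
\end{lemma}
\begin{proof}
This is immediate if the arc is residual under $x$. Otherwise $x-x'$ sends more than $U$ along it, so it lies on a cycle of the decomposition. That cycle is residual under $x'$, so it costs at least $-\nu\gamma$. Its reversal is residual under $x$, so each of its arcs has $c_\pi\le\gamma$.
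\end{proof}

For a pair $S=(x,\pi)$, let $R_S(U,\gamma)$ be the graph of arcs with residual capacity greater than $U$ and reduced cost at most $\gamma$. The \defn{classes} of a $(U,\gamma)$-solution $S$ are the strong components of $R_S(NU,N\gamma)$.

\begin{lemma}\label{lem:classes}
Let $S=(x,\pi)$ and $S'=(x',\pi')$ be $(U,\gamma)$-solutions.
\begin{enumerate}
\item[(a)] If $|x_e-x'_e|>N^2U$, then $e$ lies inside a class of $S$ and $|c_\pi(e)|\le N\gamma$.
\item[(b)] On each class of $S$, the function $\pi'-\pi$ varies by $\lesssim\gamma$.
\item[(c)] For $U_1\ge U$ and $\gamma_1\ge\gamma$, each strong component of $R_S(NU_1,\gamma_1)$ is contained in one of $R_{S'}(U_1,N\gamma_1)$.
\item[(d)] If $e$ joins two classes of $S$, then $x_e$ is within $NU$ of one of the bounds $0,u_e$, and $x'_e$ is within $2N^2U$ of the same bound.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $x'-x$ sends more than $(s+1)U_1$ along an arc. Then the arc lies on a cycle of the decomposition with value greater than $U_1$. By Lemma~\ref{lem:prox}, every arc of this cycle has reduced cost in $[-2\nu\gamma,2\nu\gamma]$ under both price functions. So the cycle lies in $R_S(U_1,N\gamma)$, and its reversal lies in $R_{S'}(U_1,N\gamma)$. Taking $U_1=NU$ gives (a).

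Now take a simple cycle of $R_S(NU_1,\gamma_1)$. Its arcs have $c_\pi\in[-\gamma,\gamma_1]$ and $c_{\pi'}\ge-2\nu\gamma$. The two sums around the cycle agree, so each arc also has $c_{\pi'}\le N\gamma_1$. Taking $U_1=U$ and $\gamma_1=N\gamma$ gives (b). For (c), each arc of the cycle either belongs to $R_{S'}(U_1,N\gamma_1)$ or carries more than $(N-1)U_1$ in $x'-x$. In the latter case its ends are strongly connected by the first paragraph.

For (d), if both arcs of $e$ had residual capacity above $NU$, they would form a cycle of $R_S(NU,N\gamma)$. The claim about $x'_e$ follows from (a).
\end{proof}

For the reference $S^*$, let $\rho(U,\gamma)$ be $\nu$ minus the number of strong components of $R_{S^*}(U,\gamma)$. This function is nonincreasing in $U$ and nondecreasing in $\gamma$.

\paragraph{Simplifying an instance.}
Suppose that the reference is a $(U,\gamma)$-solution. Each of the following operations may be applied to many edges or sets at once.
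\begin{description}
\item[Fix.] Remove $e$, and adjust the demands as if it carried a value $\bar x_e\in[0,u_e]$ with $|\bar x_e-x^*_e|\le U$.
\item[Release.] Drop a bound of a capacitated edge that $x^*_e$ does not attain. Dropping the lower bound gives a reversed uncapacitated edge carrying $u_e-x_e$.
\item[Contract.] Reweight by some $\phi$, contract disjoint sets on which $\pi^*-\phi$ varies by at most $\gamma$, and discard loops.
\item[Bypass.] Remove an uncapacitated edge $e$ in favor of a path of one or two uncapacitated edges with the same ends and cost at most $c_e+\gamma$. The path may use new vertices and edges, provided that $\pi^*$ extends so that the new edges have reduced cost at least $-\gamma$.
\end{description}

\begin{lemma}\label{lem:lift}
After any of these operations, the reference induces a $(\lesssim U,\lesssim\gamma)$-solution of the new instance. Any $(\lesssim U,\lesssim\gamma)$-solution of the new instance can be converted into one of the old instance in $\Oh(s)$ time.
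\end{lemma}
\begin{proof}
The first claim is clear except for Bypass. There, move the flow of $e$ onto its path. If $x^*_e>0$, the path has reduced cost at most $2\gamma$, so each of its edges has slack at most $3\gamma$.

The conversion uses two observations.

(i) Suppose that every arc with $x^*$-residual capacity above $U$ has $c_\pi\ge-\gamma$. Empty the edges with $c_\pi>\gamma$, saturate those with $c_\pi<-\gamma$, and take a least-error flow on the rest. Comparing with $x^*$ shows that this flow and $\pi$ form a $(\lesssim U,\gamma)$-solution.

(ii) Suppose that $x$ has error at most $U$, and that every arc with $x$-residual capacity above $U$ has $c_{\pi^*}\ge-\gamma$. Theorem~\ref{thm:sssp} finds a $\pi$ with the same property. Saturating the arcs with $c_\pi<-\gamma$ then gives a $(\lesssim U,\gamma)$-solution.

Now apply Lemma~\ref{lem:prox} to the given solution and the induced reference. After Fix, the given flow together with $\bar x$ satisfies (ii), up to $\lesssim$. After the other operations, the given prices satisfy (i), up to $\lesssim$. In particular, a discarded loop has nearly the same reduced cost under these prices as under $\pi^*$. A bypassed edge inherits both inequalities from its path, whose edges carry at least $x^*_e$ in the induced reference.
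\end{proof}

\section{Algorithm Overview}\label{sec:overview}

Fix a task. All tolerances in this section satisfy $U\ge U_0$ and $\gamma\ge\gamma_0$.

\subsection{Refining one tolerance}

The basic subroutine handles instances in which only one side of the data is real.

\begin{theorem}\label{thm:oneside}
An optimal flow and prices for a feasible, bounded instance can be found in $\Oh(s)$ time with high probability if either
\begin{enumerate}
\item[(a)] the costs are polynomially bounded integers, or
\item[(b)] the demands and finite capacities are polynomially bounded integers.
\end{enumerate}
The flow returned is basic.
\end{theorem}

\begin{lemma}[Refinement]\label{lem:refine}
Given a $(U,\gamma)$-solution, in $\Oh(s)$ time we can lower $U$ to $\max(U/2,U_0)$, or lower $\gamma$ to $\max(\gamma/2,\gamma_0)$, while leaving the other tolerance unchanged.
\end{lemma}

Thus a polynomial loss in either tolerance can always be repaired in $\Oh(s)$ time. This keeps the losses of Lemma~\ref{lem:lift} from accumulating.

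\subsection{Blocks}

A block is a rectangle of tolerances. Given solutions at two opposite corners, a smaller task supplies a solution at the finest corner.

\begin{lemma}\label{lem:block}
Let $U\ge N^2U'$ and $\gamma\ge N^2\gamma'$. Given a $(U,\gamma')$-solution and a $(U',\gamma)$-solution, finding a $(U',\gamma')$-solution reduces in $\Oh(s)$ time to one subtask with at most
\[ 2\bigl(\rho(U',M\gamma)-\rho(MU,\gamma')\bigr) \]
vertices and no parallel uncapacitated edges. Its numbers of loose, capacitated, and interior edges are at most the numbers of original edges with slack in $(\gamma',M\gamma]$, with capacity in $(U',MU]$, and with room in $(U',MU]$, respectively.
\end{lemma}

If $U<N^2U'$ or $\gamma<N^2\gamma'$, refinement alone crosses the block.

\subsection{Sparsification}

\begin{lemma}\label{lem:sparsify}
Suppose that a task has no parallel uncapacitated edges and at most $K$ loose edges, for a given $K\ge1$. With high probability, it reduces in $\Oh(s)$ time to a task with $\Ot(\nu)$ vertices, the same capacitated edges, $\Ot(K)$ loose edges, and at most twice as many interior edges. The new task has $\Ot(\sqrt K)$ uncapacitated edges per nonisolated vertex, on average.
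\end{lemma}

If a task has no interior edge, we can do better: Fix all of its uncapacitated edges at $0$.

\subsection{Splitting intervals}

An \defn{interval} is a request to lower one tolerance from its current value to a target $\theta$, with the other tolerance held fixed. It is a \defn{cost interval} if it lowers $\gamma$, and a \defn{flow interval} if it lowers $U$. Each interval carries an integer \defn{complexity}, defined in Section~\ref{sec:split}, which the algorithm knows.

\begin{lemma}\label{lem:split}
Any request can be made an interval of complexity $O(m)$. An interval of complexity $0$ can be crossed in $\Oh(s)$ time. An interval of complexity $r>0$ and target $\theta$ can be crossed by $\Ot(\tau)$ iterations of the following form.
\begin{enumerate}
\item In $\Oh(s)$ time, select a subinterval with complexity at most $r/\tau$ and target $\theta'\ge\theta$.
\item Cross the subinterval by any method, unless the tolerance is already at most $\theta'$.
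\item Refine the tolerance by a factor $M$, stopping if it reaches $\theta$.
\end{enumerate}
\end{lemma}

The \defn{span} of an interval from $\theta_1$ down to $\theta$ is $(\theta,M\theta_1]$. Repeated splitting produces a tree of depth $O(1/\eps^2)$. Because of step 3, two intervals in this tree have disjoint spans unless one descends from the other.

\subsection{The full algorithm}

Let $K'=K/(t\log^C m)$, where $C$ is large enough to absorb the polylogarithmic factor in Lemma~\ref{lem:sparsify}. Start with a least-error flow and $\pi=0$. These form a $(U_0,\gamma)$-solution for $\gamma=\max(\gamma_0,\max_e|c_e|)$. It remains to cross the cost interval with target $\gamma_0$. Any interval of positive complexity can be crossed in two ways: by \emph{splitting}, as in Lemma~\ref{lem:split}, or \emph{directly}, as follows.

\paragraph{Crossing a cost interval from $\gamma$ to $\gamma'$ directly.}
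Save the current $(U_0,\gamma)$-solution. Find prices under which all uncapacitated edges have reduced cost at least $-\gamma'$. Saturate the edges with smaller reduced cost, and empty all others. This is a $(U,\gamma')$-solution for some $U\ge U_0$. Then cross the flow interval from $U$ to $U_0$.

\paragraph{Crossing a flow interval from $U$ to $U'$ directly.}
Apply Lemma~\ref{lem:block} to the current $(U,\gamma')$-solution and the saved solution. If $K'\ge D$, sparsify the subtask by Lemma~\ref{lem:sparsify} with parameter $2K'$. If $K'<D$, remove its uncapacitated edges instead. Solve the result recursively with parameter $K/t$.

\medskip
The better of the two ways depends on the reference. The algorithm therefore runs both on separate copies of its state, alternating single steps, and keeps the first output that passes a feasibility and reduced-cost check. Such choices are nested to depth $O(1/\eps^2)$. Hence the running time is within a constant factor of the time spent along \emph{any} rule for making the choices, including a rule that knows the reference. All bounds below hold whichever valid solutions are returned along the way.

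\paragraph{Proof of Theorem~\ref{thm:step}.}
Call a cost interval \defn{heavy} if $\nu^2>K'\ge D$ and its span contains the slacks of more than $K'$ edges. Call a flow interval \defn{heavy} if its span contains the capacities of more than $K'$ edges, or the rooms of more than $K'/D$ edges. We analyze the rule that splits heavy intervals and crosses the others directly.

Since the task is $K$-bounded, at most $\Ot(t)$ heavy intervals of one kind can have disjoint spans. So there are $\Ot(t\tau)$ cost intervals, each with $\Ot(t\tau)$ flow intervals. The time outside the recursive calls is therefore $\Oh(s)$.

\emph{The subtasks are $(K/t)$-bounded.} A subtask from Lemma~\ref{lem:block} has at most $K'$ capacitated edges and at most $K'/D$ interior edges. If $K'<D$, it has no interior edge, and at most $K'$ edges survive the removal. If $K'\ge D$, then either it has at most $K'$ loose edges, or it has at most $\nu^2+K'\le2K'$ edges altogether. In both cases Lemma~\ref{lem:sparsify} applies. This also proves property 2.

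\emph{Property 3.} The blocks of one cost interval have disjoint flow spans, so together they receive at most $k$ capacitated edges. If the first cost interval is not heavy, it is the only one; this holds in particular when $K<Dt$. Otherwise $\nu>\sqrt{K'}$, and the total is $\Ot(t\tau K)=\Oh(\nu\sqrt K)$.

\emph{Property 1.} Say that a block \emph{counts} $a\in\{1,\dots,\nu\}$ if $\rho(MU,\gamma')<a\le\rho(U',M\gamma)$. By Lemmas~\ref{lem:block} and~\ref{lem:sparsify}, it suffices to show that $\Ot(t\tau^2)$ blocks count each $a$. Define the staircase
\[ h(\gamma)=\inf\{U\ge0:\rho(U,\gamma)<a\}\in[0,\infty]. \]
It is nondecreasing, and $\rho(U,\gamma)\ge a$ exactly when $U<h(\gamma)$. If a block counts $a$, then its flow span $(U',MU]$ meets the range $J=[h(\gamma'),h(M\gamma)]$. The ranges $J$ of different directly crossed cost intervals have disjoint interiors, because those intervals have disjoint spans.

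Consider the heavy flow intervals whose spans meet the range $J$ of their own cost interval. For each cost interval and each depth, at most two of these spans contain an end of $J$. This accounts for $\Ot(t\tau)$ of them. The remaining spans lie in the interiors of the ranges. At each depth they are therefore disjoint, even across different cost intervals, so there are $\Ot(t)$ of them.

The flow interval of a block that counts $a$ is either one of the $\Ot(t\tau)$ roots, or a child of one of these $\Ot(t\tau)$ heavy intervals. Each heavy interval has $\Ot(\tau)$ children.\qed

\section{Refinement and Blocks}\label{sec:blocks}

\paragraph{Proof of Lemma~\ref{lem:refine}.}
Let $(x,\pi)$ be the given solution.

\emph{Lowering $\gamma$.} We may assume $\gamma\ge2\gamma_0$ and $\gamma>0$. Put $\eta=\gamma/4$, and let $\tilde c_e$ be $\lceil c_\pi(e)/\eta\rceil+1$, clipped to $[-30\nu,30\nu]$. No simple cycle of uncapacitated edges has negative $\tilde c$-cost. If no edge of the cycle is clipped, this follows from the reference. Otherwise it follows because these edges all have $\tilde c\ge-3$.

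Use Theorem~\ref{thm:oneside}(a) to find an optimal pair $(\tilde x,p)$ for the costs $\tilde c$ and the net inflows of $x$. The pair $(x,0)$ is a $(0,6)$-solution of this instance. By Lemma~\ref{lem:prox}, no arc of cost $-30\nu$ is residual under $\tilde x$. Every other arc has $c_\pi\ge\eta(\tilde c-2)$. Hence $(\tilde x,\pi+\eta p)$ is a $(U,\gamma/2)$-solution.

\emph{Lowering $U$.} We may assume $U\ge2U_0$ and $U>0$. Change each cost by at most $\gamma$ so that all residual arcs have $c_\pi\ge0$. Put $\eta=U/N$. In the residual graph, round the capacities and the unmet demands toward zero to multiples of $\eta$, and cap the capacities at $2U$. Trimming and rounding down the paths of $x^*-x$ shows that a least-error flow in this integral instance leaves a true error of at most $U/4$.

Use Theorem~\ref{thm:oneside}(b) to find a cheapest flow with the same net inflows as that least-error flow. It remains cheapest without the cap, since costs are nonnegative and acyclic flows respect the cap. Find optimal prices for the uncapped instance by Theorem~\ref{thm:sssp}, and add the flow to $x$. Any arc of negative reduced cost now has residual capacity below $\eta$. Saturating these arcs gives a $(U/2,\gamma)$-solution for the original costs.\qed

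\paragraph{Proof of Lemma~\ref{lem:block}.}
Let $(x^A,\pi^A)$ be the $(U,\gamma')$-solution, with classes $\mathcal P$. Let $(x^B,\pi^B)$ be the $(U',\gamma)$-solution, with classes $\mathcal Q$. Build the subtask as follows.
\begin{enumerate}
\item Fix at $x^B_e$ every edge that joins two classes of $\mathcal Q$, has $|c_{\pi^B}(e)|>N\gamma$, or has $u_e\le U'$.
\item Reweight by $\pi^A$, and Contract the classes of $\mathcal P$.
\item For each remaining edge with $5N^2U<u_e<\infty$, Release the bound farther from $x^A_e$.
\item Bypass parallel uncapacitated edges by the cheapest one, and discard isolated vertices.
\end{enumerate}
Parts (a), (b), and (d) of Lemma~\ref{lem:classes} justify steps 1, 2, and 3, with tolerances $\lesssim U'$ and $\lesssim\gamma'$. By Lemma~\ref{lem:lift}, the result is a task with targets $m^CU'$ and $m^C\gamma'$ for a large constant $C$. Its solution lifts to the original instance and is then refined to tolerances $(U',\gamma')$.

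Each remaining edge has slack $\lesssim\gamma$, by Lemma~\ref{lem:classes}(b) applied to $\mathcal Q$. It has room at most $2N^2U$, by part (d). The construction changes slacks by $\lesssim\gamma'$, and step 4 adds together at most $s$ rooms. So a loose edge of the subtask comes from an edge with slack above $\gamma'$, and an interior edge comes from an edge with room above $U'$. This proves the three edge counts.

Identify each graph $R_{S^*}(\cdot,\cdot)$ with its partition into strong components. By Lemma~\ref{lem:classes}(c), each partition in the following list refines the next:
\[ R_{S^*}(N^2U,\gamma'),\quad \mathcal P,\quad R_{S^*}(U,N^2\gamma'),\quad R_{S^*}(N^2U',\gamma),\quad \mathcal Q,\quad R_{S^*}(U',N^2\gamma). \]
A class of $\mathcal P$ survives only if it shares its class of $\mathcal Q$ with another. So at most $2(|\mathcal P|-|\mathcal Q|)$ vertices remain, which gives the vertex bound.\qed

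\section{Normalizing Costs and Sparsifying}\label{sec:norm}

The reference makes all but a few reduced costs small. We can efficiently find prices that do nearly as well. The proof adapts the tree sampling of R\"acke~\cite{Rac08} and M\k{a}dry~\cite{Mad10}.

\begin{lemma}\label{lem:norm}
There is a $\beta=\Ot(1)$ with the following property. Given costs on $s$ edges and an integer $\sigma\ge0$, we can find prices $\phi$ in $\Oh(s)$ time such that, with high probability, the following holds for all $\gamma$. If some $\pi$ has $|c_\pi|\le\gamma$ on all but $\sigma$ edges, then $|c_\phi|\le s\gamma$ on all but $\beta\sigma$ edges.
\end{lemma}
\begin{proof}
Consider an undirected multigraph with weights $w>0$ and a spanning forest $T$. Let $\mathrm{load}(f)$ be the weight of the fundamental cut of $f$ if $f\in T$, and $0$ otherwise. We first sample a $T$ with $\mathbb E[\mathrm{load}(f)]=\Ot(w_f)$ for every $f$.

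Start with multipliers $\mu_f=1$, let $\bar\mu$ denote their current mean, and write $r_f=\mathrm{load}(f)/w_f$. Repeat the following $t$ times. Compute a spanning forest of low $w$-weighted stretch~\cite{AN19,Mad10} for the lengths $(\mu_f+\bar\mu)/w_f$. The stretch guarantee says that $\sum_f(\mu_f+\bar\mu)r_f\le as\bar\mu$ for some $a=\Ot(1)$. Let $F$ consist of the forest edges with $r_f\le t$; at most $as/t$ are omitted. Multiply $\mu_f$ by $1+r_f/t$ for each $f\in F$.

Each round multiplies $\sum\mu_f$ by at most $1+a/t$, so no multiplier exceeds $se^a$. Hence a uniformly random round has $\mathbb E[r_f\mathbf 1_{f\in F}]\le\log_2(se^a)$. Contract its forest $F$. Sample a cut sparsifier~\cite{BK15} of the result. It is a reweighted subgraph with $\Ot(s/t)$ edges that preserves each weight in expectation and, with high probability, all cuts within a factor $2$. Recursively sample a forest $T'$ in it, and return $F\cup T'$.

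The fundamental cut of $f\in F$ in $F\cup T'$ is the symmetric difference of its old cut with the cuts of those edges of $T'$ that cross the old cut. So each level of recursion multiplies the expected load by $\Ot(1)$, counting only outcomes in which all sparsifiers succeed. There are $O(1/\eps)$ levels.

Now take $w=1$, and let $\phi$ make the edges of $T$ cost $0$. Fix the smallest $\gamma$ that satisfies the hypothesis, and fix its $\sigma$ exceptional edges. Every edge whose fundamental cycle avoids them has $|c_\phi|\le s\gamma$. With constant probability, at most $\beta\sigma$ edges fail this condition. Take the best of $O(\log m)$ samples.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:sparsify}.}
Reweight by Lemma~\ref{lem:norm} with $\sigma=\lfloor K\rfloor$, and adjust $\pi^*$ accordingly. Keep the capacitated edges and the $\Ot(K)$ edges with $|c|>s\gamma_0$. Partition the other edges, ignoring direction, into subgraphs of conductance at least $\varphi=1/\Ot(1)$, with each vertex in $O(\log m)$ subgraphs~\cite{SW19}.

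Consider one subgraph $H$, and let $K_H$ be its number of loose edges. Delete these edges, and call the remaining component of largest volume the \emph{core}. By the conductance bound, the vertices outside the core have volume at most $2K_H/\varphi$. On the core, $\pi^*$ varies by $\lesssim\gamma_0$.

Call a vertex \emph{high} if its degree in $H$ is at least $\sqrt K$. At most $q=\lceil2\sqrt K/\varphi\rceil$ high vertices lie outside the core. Keep every edge of $H$ with an end that is not high. Among the other edges, let each vertex keep $q+1$ outgoing and $q+1$ incoming edges, or all of them if it has fewer. Replace each remaining edge $(v,w)$ by the path $v\to z_H\to w$, where $z_H$ is one new vertex for $H$, and the new edges are shared and have cost $0$.

To see that this is a Bypass, give $z_H$ the $\pi^*$-value of a core vertex. The vertex $v$ kept edges to $q+1$ distinct high vertices, and one of them lies in the core. So $\pi^*(z_H)-\pi^*(v)\lesssim\gamma_0$. Symmetrically, $\pi^*(w)-\pi^*(z_H)\lesssim\gamma_0$. Lemma~\ref{lem:lift} and refinement now give the reduction, with polynomially larger targets for the new task.

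A new edge is loose only if its old endpoint lies outside the core, so there are $\Ot(K)$ loose edges. Each old interior edge accounts for at most two new ones. Each vertex accounts for $\Ot(\sqrt K)$ edges from the subgraphs. Finally, if $\nu'$ vertices are nonisolated, then at most $\min(\nu'^2,\Ot(K))=\Ot(\nu'\sqrt K)$ uncapacitated edges were kept because of their cost.\qed

\section{Splitting Intervals}\label{sec:split}

This section proves Lemma~\ref{lem:split}.

\subsection{Cost intervals}

Consider a graph with costs whose edges are deleted over time, and call the remaining edges \defn{live}. In this subsection, a cycle may use an edge backward at the negated cost. A pair $(X,\theta)$ is a \defn{cover} if $|c_e|\le\theta$ for all live edges $e\notin X$. Its \defn{skeleton} is the graph on the live edges of $X$ obtained by contracting all other live edges. Reweighting by prices on the skeleton changes no live cost outside $X$.

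\begin{lemma}\label{lem:select}
Let $(X,\theta)$ be a cover with $|X|\le r$. Given its skeleton, a \defn{selection} takes $\Oh(r)$ time, reweights the skeleton, and returns a cover $(X',\theta')$ with $X'\subseteq X$, $|X'|\le r/\tau$, and $\theta'\ge\theta$.

Suppose that after each selection, and before the next, deletions leave only live cycles of absolute cost at most $\theta'/N$. Then with high probability only $\Ot(\tau)$ selections have $\theta'>N\theta$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:norm} to the skeleton with $\sigma=\lfloor r/(\beta\tau)\rfloor$. Let $X'$ be the $\lfloor\beta\sigma\rfloor$ edges of largest absolute cost. Let $\theta'$ be the larger of $\theta$ and the next absolute cost.

Between two selections, deletions split the skeleton vertices into pieces. Identify each old vertex with its piece that holds the most ends of edges of $X$. Call an edge \emph{disturbed} if it is deleted or has an end in another piece. An end can move to such a piece at most $\log_2(2r)$ times, so there are $\Ot(r)$ disturbances in total.

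The undisturbed edges form a common subgraph of the old and new skeletons. Suppose $\theta'>N\theta$. Then every cycle of this subgraph has absolute cost at most $\theta'/N+s\theta<\theta'/s$. Pricing along a spanning forest brings all its costs below $\theta'/s$ in absolute value. By Lemma~\ref{lem:norm}, more than $\sigma$ edges must have been disturbed. The bound follows because $\sigma+1>r/(\beta\tau)$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:split} for cost intervals.}
Whenever we obtain a $(U_0,\gamma)$-solution $(x,\pi)$, we delete from the live set each edge that joins two classes or has $|c_\pi(e)|>N\gamma$. We record $\bar x_e=x_e$ for it. The instance itself is unchanged; the live set and its reweighted costs are only bookkeeping. By Lemma~\ref{lem:classes}, each deleted edge has $|\bar x_e-x^*_e|\le N^2U_0$. Also, each live edge has slack $\lesssim\gamma$, so each live cycle has absolute cost $\lesssim\gamma$.

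An interval with target $\theta$ carries a cover $(X,\theta)$, and its complexity is $|X|$. Initially $X=E$. Subintervals come from Lemma~\ref{lem:select}. After step 3, either the interval is crossed or $\gamma\le\theta'/M$, so the hypothesis of that lemma holds. An iteration with $\theta'\le N\theta$ is the last.

If $X=\emptyset$, Fix all deleted edges at $\bar x$. After reweighting, every remaining edge has $|c_e|\le\theta$. So a least-error flow gives a $(\lesssim U_0,\theta)$-solution, which we lift and refine.\qed

\subsection{Flow intervals}

\paragraph{Proof of Lemma~\ref{lem:split} for flow intervals.}
Here $\gamma$ is fixed. Maintain a partition of $V$ into \emph{groups}. Whenever we obtain a $(U,\gamma)$-solution $(x,\pi)$, merge groups so that each of its classes lies within one group. Since $U$ only decreases, Lemma~\ref{lem:classes}(b) shows that $\pi^*-\pi$ varies by $\lesssim\gamma$ on every group, for the current $\pi$.

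Call an edge between groups \emph{crossing}. By Lemma~\ref{lem:classes}(d), a crossing edge has room at most $2N^2U$. Once $u_e>5N^2U$, we also know which bound is nearer to $x^*_e$. We then record that bound as $\bar x_e$ and call $e$ \emph{settled}. Unsettled edges have $\bar x_e=0$. The \emph{imbalance} of a group is its total demand minus its net inflow under $\bar x$.

The \emph{items} are the unsettled crossing edges, valued at their capacities, and the groups, valued at their absolute imbalances. Comparing $\bar x$ with $x^*$ shows that all values are $\lesssim U$. The complexity of an interval with target $\theta$ is the number $r$ of items whose value exceeds $\theta$ at its start.

If $r=0$, reweight by $\pi$ and Contract the groups. The flow $\bar x$ has error at most $\nu\theta$. Every arc with $\bar x$-residual capacity above $\theta$ belongs to a settled edge, and so is residual under $x^*$. Observation (ii) in the proof of Lemma~\ref{lem:lift} gives a $(\lesssim\theta,\lesssim\gamma)$-solution, which we lift and refine.

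If $r>0$, each iteration takes $\theta'$ to be the larger of $\theta$ and the $(\lfloor r/\tau\rfloor+1)$st largest current value. To count the iterations, \emph{mark} the $r$ initial items and the groups containing an end of a marked edge. A merged group is marked if any of its parts is. There are at most $3r$ marked items, and their number never increases. Unmarked groups and edges can change an imbalance by at most $N\theta$ in total.

Consider an iteration that is not the last. It has $\theta'>M\theta$, and it ends with $U\le\theta'/M$, so with all values below $\theta'/2$. Each of its $\lfloor r/\tau\rfloor+1$ largest items was marked. Each edge among them has ceased to be an item. Each group among them has either merged with another marked group or had a marked incident edge settled. So the number of marked items has dropped by at least $r/(3\tau)$, which can happen at most $9\tau$ times.\qed

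\section{Instances with One Real Side}\label{sec:oneside}

This section proves Theorem~\ref{thm:oneside}. It uses only Theorem~\ref{thm:sssp} and Lemmas~\ref{lem:norm} and~\ref{lem:select} from the earlier sections. The starting point is the method of~\cite{CKL24} for incremental strong components, in which a barrier makes flows grow and edges with large flow are contracted. The additional difficulty is to feed a real objective with many terms into that process cheaply.

Let $W\subseteq\mathbb R^E$ be either the cycle space or the cut space of a graph with $s$ edges. Each of these spaces is the orthogonal complement of the other. We use the dynamic min-ratio cycle and min-ratio cut structures in the following form.

\begin{theorem}[{\cite[Section 3]{CKL24}; \cite[Definition 5.2 and Theorem 5.4]{BCK24}}]\label{thm:oracle}
Let lengths $\ell>0$ and a gradient $g$, given as $O(\log m)$-bit fixed-point numbers, undergo updates to single coordinates. For some $\alpha=m^{o(1)}$, a deterministic structure maintains an implicit $d\in W$ and the value $g\cdot d$, where
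\[ \sum_e\ell_e|d_e|\le1,\qquad g\cdot d\le\frac1\alpha\min\Bigl\{g\cdot w: w\in W,\ \sum_e\ell_e|w_e|\le1\Bigr\}. \]
The vector $d$ depends only on the updates. The structure can add $\delta d$ to an accumulator for $0\le\delta\le1$, and can read any coordinate of the accumulator. It reports each coordinate $e$ that has moved by $1/\ell_e$ since its last report or update. Initialization takes $sm^{o(1)}$ time. The amortized time and number of reports per operation are $m^{o(1)}$.
\end{theorem}

We call this structure the \defn{oracle}. It supports the following lemma.

\begin{lemma}\label{lem:track}
Let $a\in\mathbb Z^E$ and $z\in\mathbb R^E$. Suppose that $x^*\in z+W$ and $p^*\in a+W^\perp$ are nonnegative, with $x^*\cdot p^*=0$. Suppose also that $p^*$ is integral, and that $\|a\|_\infty,\|p^*\|_\infty\le S=m^{O(1)}$. Let $\xi=1/(100S)$.

A deterministic procedure that knows only $W$, $a$, and $S$ maintains a shrinking set $L\subseteq E$ of live coordinates through up to $m^2$ \defn{stages}. In each stage it receives a polynomially bounded fixed-point vector $v\in\mathbb R^L$. For some $\lambda>0$, this vector must be within $\ell_1$ distance $\xi$ of the restriction to $L$ of a vector in $\lambda z+W$. Either $\lambda$ must be twice its previous value, or $\|v\|_1\le\xi$. Then:
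\begin{enumerate}
\item $p^*$ vanishes outside $L$;
\item after each stage, $\lambda x^*_e\le m^{O(1)}$ for all $e\in L$; and
\item the total time is $\Oh\bigl(s+\sum(1+|\mathrm{supp}\,v|)\bigr)$, where the sum is over the stages.
\end{enumerate}
\end{lemma}

The procedure keeps a positive vector $f\in\mathbb R^L$ and an explicit approximation $\bar f$ to it. From now on, all vectors and the space $W$ are restricted to $L$. Write
\[ \|y\|=\sum_{e\in L}|y_e|/\bar f_e,\qquad T(y)=\min_{w\in W}\|y+w\| . \]
In the oracle, dead coordinates get a length so small that it at most doubles the length of any cycle or cut with a live edge. The gradients we use, regarded as functionals on $W$, depend only on live coordinates. So after doubling $\alpha$, the oracle works for the restricted space. Step sizes are dyadic, so $O(\log m)$ bits suffice throughout.

\subsection{Shortening a sparse vector}

The next lemma reduces an additive error over several rounds, in the spirit of Sherman's composition of solvers~\cite{She17}.

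\begin{lemma}\label{lem:shorten}
There is a $C_0=m^{o(1)}$ with the following property. Given $B\ge1$ and a polynomially bounded $h$ with at most $q$ nonzero entries, $\Oh(q)$ oracle operations either show that $T(h)>B$, or produce an implicit $y\in h+W$ with $\|y\|\le C_0B$. In the second case, they also list all coordinates with $|y_e|/\bar f_e>C_0B/q$.
\end{lemma}
\begin{proof}
Let $Q=\mathrm{supp}\,h$ and $H=\|h\|$. We may assume $H\ge B$. We describe one round. Give the oracle the lengths $1/\bar f_e$ outside $Q$, and $(B/H)/\bar f_e$ on $Q$. Start with $\theta=0$ and $w=0$, and consider
\[ \Psi=\sum_{e\in Q}\psi\bigl((\theta h_e+w_e)/\bar f_e\bigr), \]
where $\psi(0)=0$ and $\psi'(u)$ is $utq/H$ clipped to $[-1,1]$. Let $g$ be the gradient of $\Psi$ with respect to $w$. Take $j=\Theta(\alpha^2t^2q)$ steps, each of which adds $1/j$ to $\theta$ and $(3\alpha B/j)d$ to $w$.

Suppose that $\|h+w^*\|\le B$ for some $w^*\in W$. Then $w^*$ has oracle length at most $3B$. So the first-order change of $\Psi$ in one step is
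\[ (g\cdot h+3\alpha B\,g\cdot d)/j\le g\cdot(h+w^*)/j\le B/j . \]
A coordinate of $g$ is refreshed only when the argument of $\psi$ has moved by $\Theta(\alpha H/j)$. The oracle's reports detect movement due to $w$, and a heap detects movement due to $\theta$. Thus the value of $\psi'$ in use is always accurate to $O(1/(\alpha t))$. The arguments move by $O(\alpha H)$ in total, so finally $\Psi\le B+O(H/t)$.

Since $\psi(u)\ge|u|-H/(tq)$, the part of $h+w$ on $Q$ has norm at most $B+O(H/t)$. This can be checked explicitly, and failure shows $T(h)>B$. The part outside $Q$ has norm at most $3\alpha B$. Each unreported coordinate outside $Q$ contributes $O(\alpha B/j)\le B/q$.

Repeat on the part on $Q$, with $B$ replaced by $(1+3\alpha)B$. After $O(1/\eps)$ rounds, $H$ is at most a constant times the current $B$. So $C_0=\alpha^{O(1/\eps)}$ suffices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:track}}

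We use parameters $\kappa=m^{-o(1)}$, fixed below, and $\eta$, a small constant times $\kappa/\alpha$. Initially $f_e=1/S$. We keep $\bar f_e=(1\pm O(\eta))f_e$, and change $\bar f_e$ only when its relative error is at least $\eta$. If $\bar f_e>m^4$, then $e$ leaves $L$. If $\bar f_e<1/(10S)$, then $f_e$ is doubled, which we call a \emph{raise}. The analysis uses the potential
\[ \Phi=\sum_{e\in L}\bigl(p^*_ef_e+\ln(2m^4/f_e)\bigr). \]
Its terms are nonnegative, and its initial value is $\Ot(s)$. A raise lowers it by at least $1/2$.

\paragraph{Centering.}
One oracle has lengths $1/\bar f$ and gradient $a-1/\bar f$, with gradient $a_e$ on dead coordinates. While property 1 holds, this gradient agrees on $W$ with $p^*-1/\bar f$. As long as $g\cdot d\le-\kappa/\alpha$, add $\eta d$ to $f$. Each such step lowers $\Phi$ by $\Omega(\eta\kappa/\alpha)$.

When no step or raise applies, we are \emph{at rest}. By $\ell_1$--$\ell_\infty$ duality, there is then a $p$ with
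\begin{equation}\label{eq:rest}
p-p^*\in W^\perp,\qquad |p_ef_e-1|\le3\kappa\quad(e\in L).
\end{equation}
Put $\Gamma=(p-p^*)\cdot z=p\cdot x^*\ge0$. Since $x^*\in z+W$ is nonnegative,
\begin{equation}\label{eq:gap}
\lambda\|x^*\|\le2\lambda\Gamma\qquad\text{and}\qquad T(v)\le2\lambda\Gamma+1 .
\end{equation}

\paragraph{Feeding.}
A stage adds a vector of $v+W$ to $f$ in small \emph{feeds}, centering before and after each one. A feed adds $\delta y$, where $y\in v+W$ and $\|\delta y\|\le\eta$. The coefficients $\delta$ of a stage sum to $1$. By~\eqref{eq:rest}, a feed changes $\Phi$ by at most
\begin{equation}\label{eq:feed}
-\delta\lambda\Gamma+O(\delta+\kappa\eta)\le O(\delta+\kappa\eta).
\end{equation}
We need a short $y$ at all times, but cannot afford to recompute it after every change of $\bar f$. So we maintain it in levels $i=i_0,\dots,0$, where $i_0=O(1/\eps)$ is least with $t^{i_0}\ge|\mathrm{supp}\,v|$.

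Keep a guess $B$ for $T(v)$, initially $1$ in each stage, and let $B_i=(3C_0)^{i_0-i+1}B$. Level $i$ is built by applying Lemma~\ref{lem:shorten}, with $q=2t^i$ and bound $B_i/C_0$, to a vector $h_i$. At the top, $h_{i_0}=v$. Call the result $y_i$. Let $Q_i$ contain the coordinates with $|y_{i,e}|/\bar f_e>B_i/t^{i-1}$, together with those that die or whose $\bar f_e$ changes after the build. Let $r_i$ be $y_i$ with the coordinates in $Q_i$ set to zero. Then $\|r_i\|\le B_i$ at all times.

When level $i-1$ is built, its input $h_{i-1}$ is the part of $y_i$ on $Q_i$, plus the entries removed from the higher $r_j$ since level $i$ was built. This vector is supported on $Q_i$ and lies in $v-\sum_{j\ge i}r_j+W$. So $T(v)\le B$ implies $T(h_{i-1})\le3B_i=B_{i-1}/C_0$. If a build fails, then $T(v)>B$; we double $B$ and rebuild all levels.

An \emph{event} is a feed, a death, or a change of some $\bar f_e$. Once level $i$ has seen at least $t^{i-1}$ events, it and all lower levels are rebuilt at the next rest. Hence $|Q_i|\le2t^{i-1}$ whenever level $i-1$ is built. Level $0$ is fresh at every feed, and has $Q_0=\emptyset$. So $y=\sum_ir_i$ lies in $v+W$, and $\|y\|\le2B_0$. We feed with $\delta=\eta/(2B_0)$, or with whatever remains of the stage. Rebuilding takes $\Oh(1)$ time per event, plus $\Oh(1+|\mathrm{supp}\,v|)$ per stage.

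The additions themselves are deferred. During one lifetime of level $i$, its feeds change each coordinate by at most $\eta\bar f_e$ (up to a factor $2$), which the accuracy of $\bar f$ tolerates. At the end of the lifetime, we replay the updates of the build on second copies of its oracles. These reproduce the same directions, which we add with coefficients multiplied by the total $\delta$ of the lifetime. The $O(t^i)$ coordinates of $\mathrm{supp}\,h_i$, and those of $Q_i$, are corrected explicitly. Lagging copies also let us read a coordinate of $y_i$ as a difference of accumulators. We check $\bar f_e$ whenever an oracle reports or updates $e$, and whenever $e$ is corrected. Each level and each round of Lemma~\ref{lem:shorten} has its own oracles, so there are $O(1)$ oracles in all.

\paragraph{Analysis.}
Let $\Delta$ be the sum of all decreases of $\Phi$, let $P$ be $\eta$ times the number of feeds, and let $j$ be the number of stages. The total movement of $f$, with each step measured in the current norm, is $O(P+\alpha\Delta/\kappa)$. By~\eqref{eq:feed},
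\begin{equation}\label{eq:delta}
\Delta\le\Ot(s)+O(j+\kappa P).
\end{equation}

To bound $P$, consider a rest state $f$ in a stage that doubled $\lambda$. Let $f'$ be the state at the start of the previous stage. Modulo $W$, the difference $f-f'$ is $\mu z$ for some $\mu\ge\lambda/2$, plus the raises, plus an error of $\ell_1$ norm at most $2\xi$. Put $\omega_e=f'_e/f_e$. Dropping the nonnegative terms of the coordinates that died in between,
\[ \Phi(f')-\Phi(f)\ge(p-p^*)\cdot(f-f')+\sum_{e\in L}\bigl(p_ef_e(\omega_e-1)-\ln\omega_e\bigr). \]
The first term is at least $\mu\Gamma-O(1)$ minus the number of raises. By~\eqref{eq:rest} and $\omega-1\ge\ln\omega$, each summand is at least $-3\kappa|\ln\omega_e|$. The sum of the $|\ln\omega_e|$ is at most a constant times the movement. Therefore
\begin{equation}\label{eq:gamma}
\lambda\Gamma=O(1+\alpha\Delta'+\kappa P'),
\end{equation}
where $\Delta'$ and $P'$ are the contributions of these two stages to $\Delta$ and $P$. In a stage with $\|v\|_1\le\xi$, we have $\lambda\Gamma=O(1)$ directly.

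By~\eqref{eq:gap}, the final guess $B$ of a stage also satisfies the bound~\eqref{eq:gamma}. The stage contributes at most $C_1B$ to $P$, where $C_1=C_0^{O(1/\eps)}=m^{o(1)}$ does not depend on $\kappa$. Summing over the stages and using~\eqref{eq:delta} gives
\[ P\le O(C_1\alpha)\bigl(\Ot(s)+j+\kappa P\bigr). \]
Choose $\kappa$ to be a small constant divided by $C_1\alpha$. Then $P$ and $\Delta$ are $\Oh(s+j)$. So are the number of steps and the number of events, which proves property 3.

These bounds hold for every prefix of the execution during which property 1 holds. They give $\Phi<m^4/2$ when the next coordinate $e$ dies. Then $p^*_e<1$, so $p^*_e=0$, and property 1 persists. Property 2 follows from~\eqref{eq:gap}, \eqref{eq:gamma}, and $\bar f_e\le m^4$.\qed

\subsection{Proof of Theorem~\ref{thm:oneside}}

The standard subdivision of capacitated edges makes the instance uncapacitated, with $O(s)$ edges. It suffices to find an optimal flow, since Theorem~\ref{thm:sssp} then gives the prices.

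\paragraph{(a) Integer costs.}
Join a new root to every vertex in both directions, at a cost greater than the absolute cost of any simple path. Let $s$ be the new number of edges. Multiply all costs by $4s^2$, and add to each an independent uniform integer from $[1,2s]$. Optimal flows for the new costs are optimal for the old ones.

With probability at least $1/2$, the optimal flow $x^*$ is unique, by the isolation argument of~\cite{MVV87}. Indeed, if it is not unique, then some edge is empty in one optimum and used in another. Given the other costs, at most one cost for that edge has this effect.

Apply Lemma~\ref{lem:track} with $W$ the cycle space, $a=c$, and $z=x^*$. For a weak component $Z$ of the dead edges that does not contain the root, let $b(Z)$ be its total demand. To form $v$, put $\lambda b(Z)$, rounded toward zero to a multiple of $\xi/s$, on an edge from the root into $Z$. Double $\lambda$ between stages. Initially, and whenever $v$ would be zero, increase $\lambda$ until $\lambda\max_Z|b(Z)|=\xi/s$. Stop when every $b(Z)$ is zero. A heap lists the nonzero entries of $v$. Only $1/\lambda$ is stored, and rounding is done by binary search.

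Each nonzero entry gives a live edge at $Z$ with $\lambda x^*_e\ge m^{-O(1)}$. By property 2, that edge dies within $O(\log m)$ stages. So all the vectors $v$ together have $\Ot(s)$ nonzero entries, and the time is $\Oh(s)$.

Suppose that $x^*$ is unique and $x^*_e=0$. Every residual cycle through $e$ then costs at least $1$. Residual distances from the head of $e$ give bounded, integral, optimal reduced costs $p^*$ with $p^*_e\ge1$. The procedure does not depend on $p^*$, so $e$ never dies. Thus the dead edges lie in the forest $\mathrm{supp}\,x^*$, and routing $b$ on them gives $x^*$. We check the result and repeat if necessary.

\paragraph{(b) Integer demands.}
Apply Lemma~\ref{lem:track} with $W$ the cut space, $z=c$, and $a$ a routing of $b$ on a spanning forest, ignoring signs. Now $x^*$ is the vector of optimal reduced costs, and $p^*$ is a basic optimal flow. The cost of a live cycle is a signed sum of live entries of $x^*$. So after each stage, it is at most $m^{O(1)}/\lambda$ in absolute value.

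Let $\zeta=\xi/(4s)$, and start with $\lambda=0$. For a cover $(X,\theta)$, the following procedure advances $\lambda$ until $\lambda\theta\ge\zeta$. It returns as soon as this inequality holds. We run it on $(E,0)$.
\begin{itemize}
\item If $X=\emptyset$ and $\theta=0$, stop the whole process.
\item If $X=\emptyset$ and $\theta>0$, run one stage with $\lambda=\zeta/\theta$ and $v=0$.
\item Otherwise, repeat the following. Select $(X',\theta')$ by Lemma~\ref{lem:select}, recurse on it, and then run $\Theta(\log m)$ stages that double $\lambda$.
\end{itemize}
In a doubling stage, price along a spanning forest of the skeleton of $X$, and let $v$ be $\lambda c$ on $X$, rounded to multiples of $\zeta$. Each cost in $X$ is then within $s\theta$ of zero or of the cost of a live cycle. So $v$ is polynomially bounded. The costs outside $X$ contribute an error of at most $\xi/2$.

The doubling stages establish the hypothesis of Lemma~\ref{lem:select}, and a selection with $\theta'\le N\theta$ is the last of its call. So a call makes $\Ot(\tau)$ recursive calls, each with $|X'|\le|X|/\tau$. The depth is $O(1/\eps^2)$. Hence the number of stages and the total support of the vectors $v$ are $\Oh(s)$. Skeletons are obtained in $\Ot(|X|)$ amortized time from a dynamic connectivity structure~\cite{HLT01} on the live edges outside the current $X$.

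When the process stops, all live edges have reweighted cost $0$. So all feasible flows on the live edges have the same cost, and by property 1 they include the optimal flow $p^*$. Part (a) finds one of them.\qed

\end{document}
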